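\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[mathscr]{euscript}
\usepackage[hidelinks]{hyperref}
\usepackage[skip=4pt, indent=10pt]{parskip}

\newcommand\cA{\mathscr{A}}
\newcommand\cB{\mathscr{B}}
\newcommand\cD{\mathscr{D}}
\newcommand\cF{\mathscr{F}}
\newcommand\cG{\mathscr{G}}
\newcommand\cH{\mathscr{H}}
\newcommand\cJ{\mathscr{J}}
\newcommand\cO{\mathscr{O}}
\newcommand\cQ{\mathscr{Q}}
\newcommand\cR{\mathscr{R}}
\newcommand\cS{\mathscr{S}}
\newcommand\cW{\mathscr{W}}
\newcommand\sfB{\mathsf{B}}
\newcommand\sfG{\mathsf{G}}
\newcommand\sfL{\mathsf{L}}
\newcommand\sfP{\mathsf{P}}
\newcommand\bZ{\mathbf{Z}}
\newcommand\kk{\Bbbk}
\newcommand\fb{\mathfrak{b}}
\newcommand\fg{\mathfrak{g}}
\newcommand\Wf{W^{\mathrm{fnt}}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
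\newtheorem{corollary}[subsection]{Corollary}

\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\IndPerf}{IndPerf}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}

\title{The integral Arkhipov--Bezrukavnikov--Ginzburg equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We identify the principal block of Lusztig's quantum group at a root of unity $\zeta$, of odd order $\ell$ greater than the Coxeter number, with Iwahori constructible perverse sheaves on the dual affine Grassmannian. The equivalence matches Frobenius twists with geometric Satake. It holds over $\bZ[\zeta, 1/\ell]$ and over fields of every characteristic prime to $\ell$, bad primes included. In characteristic zero it is due to Arkhipov, Bezrukavnikov and Ginzburg.
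\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In this paper we prove the quantum analogue of the Finkelberg--Mirkovi\'c conjecture with integral and modular coefficients, extending the equivalence of Arkhipov--Bezrukavnikov--Ginzburg \cite{ABG04}. We use the double centralizer method by which Dhillon and Taylor proved tame local Betti Langlands \cite{DT25b}.

\subsection*{Background}
Three kinds of representation theory are governed by the same affine Weyl group:
\begin{enumerate}
\item[-] quantum groups at roots of unity in characteristic zero,
\item[-] reductive groups in characteristic $p$,
\item[-] quantum groups at roots of unity in characteristic $p$, known as the mixed case \cite{AW92}.
\end{enumerate}

In the first case, the principal block is equivalent to perverse sheaves on the dual affine Grassmannian \cite{ABG04}. This explains Lusztig's character formula. In the second case, the same description was conjectured by Finkelberg and Mirkovi\'c \cite{FM99}. Bezrukavnikov and Riche proved it for $p$ greater than the Coxeter number, apart from one prime in each of the types $E_7$ and $E_8$ \cite{BR24}.

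To our knowledge the mixed case has remained open. In type $A$ it is the setting of $q$-Schur algebras, which control modular representations of Hecke algebras and of finite general linear groups. It also has two features that the second case lacks. There is a regular block in every characteristic, however small. And this block has an integral form whose fiber in characteristic zero is the category studied in \cite{ABG04}.

\subsection*{Notation}
Let $G$ be a complex simple group of adjoint type, with Coxeter number $h$. Let $\sfG$ be the simply connected dual group and $\sfB \subset \sfG$ its negative Borel subgroup. Write $\Lambda \supset Q$ for the weight and root lattices of $\sfG$, and $\Wf$ for the Weyl group.

Fix an odd integer $\ell > h$, prime to $3$ in type $G_2$. Let $\kk$ be a field or a Dedekind domain in which $\ell$ is invertible, and let $\zeta \in \kk^\times$ have order $\ell$.

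Write $\Rep(\sfG_\zeta)$ for the abelian category of integrable type 1 modules over Lusztig's divided power quantum group that are finitely generated over $\kk$. Define $\Rep(\sfB_\zeta)$ similarly. Pullback along the quantum Frobenius is denoted $V \mapsto V^{[1]}$.

For $\eta \in \Lambda$, let $\eta^\sharp$ be the dominant weight such that $\eta^\sharp + \rho$ is conjugate to $\ell\eta + \rho$. Over a field, the extended principal block $\Rep_0(\sfG_\zeta)$ consists of the modules whose composition factors have highest weights of the form $\eta^\sharp$. Over a Dedekind domain we impose this condition on all derived fibers.

Let $\Gr_\eta$ be the Iwahori orbit of $t^\eta$ in $\Gr \coloneqq G((t))/G[[t]]$. Our convention is that it is open in its $G[[t]]$-orbit when $\eta$ is dominant. Write $D^b_{(I)}(\Gr)$ for the complexes of $\kk$-sheaves constructible along these orbits, and $\Perv_{(I)}(\Gr)$ for the perverse ones. The standard, costandard and intersection cohomology sheaves are $\Delta(\eta)$, $\nabla(\eta)$ and $\IC(\eta)$. If $V$ is a representation of $\sfG$, always assumed projective over $\kk$, then $S_V$ is its Satake sheaf.

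\subsection*{Statement of results}
Our main theorem places no restriction on the characteristic beyond the existence of $\zeta$.

\begin{theorem}\label{Main}
There is an equivalence
\[\Psi: \Perv_{(I)}(\Gr) \simeq \Rep_0(\sfG_\zeta)\]
with the following properties.
\begin{enumerate}[label=(\alph*)]
\item There is an isomorphism $\Psi(\cF * S_V) \simeq \Psi(\cF) \otimes V^{[1]}$, natural in $\cF$ and $V$.
\item It extends to a fully faithful functor $D^b_{(I)}(\Gr) \rightarrow D^b\Rep(\sfG_\zeta)$.
\item Over a field, it sends $\Delta(\eta)$, $\nabla(\eta)$ and $\IC(\eta)$ to the Weyl module $V(\eta^\sharp)$, the induced module $H^0(\eta^\sharp)$ and the simple module $L(\eta^\sharp)$.
\end{enumerate}
\end{theorem}

Passing to Grothendieck groups gives a form of Lusztig's character formula that is valid at every prime.

\begin{corollary}\label{Characters}
Let $\kk$ be a field, and let $e(\nu, \eta)$ be the Euler characteristic of the stalk at $t^\nu$ of the sheaf $\IC(\eta)$ with coefficients in $\kk$. Then
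\[\ch L(\eta^\sharp) = \sum_{\nu \in \Lambda} (-1)^{\dim \Gr_\nu} e(\nu, \eta) \ch V(\nu^\sharp).\]
\end{corollary}

It follows that the adjustment matrix of the principal block, which decomposes the reductions modulo $p$ of the simple modules of characteristic zero, is the decomposition matrix for perverse sheaves on $\Gr$. In particular it is independent of $\ell$. By Theorem \ref{Main}, the block itself is independent of $\ell$.

\subsection*{Construction of the functor}
Both sides will be compared to equivariant coherent sheaves on the derived scheme
\[\Omega \coloneqq \{1\} \times_\sfG \sfB.\]
The quotient $\Omega/\sfB$ is the derived fiber of the Grothendieck--Springer map $\sfB/\sfB \rightarrow \sfG/\sfG$ over the identity. Our functor is a composite
\[D^b_{(I)}(\Gr) \xrightarrow{\ \iota^!\ } \Coh_\sfB(\Omega) \xrightarrow{\ \Theta\ } D^b\Rep(\sfB_\zeta) \xrightarrow{\ \Ind\ } D^b\Rep(\sfG_\zeta).\]

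The first arrow follows the idea of \cite{DT25b}. There the affine Hecke category is approximated by the centralizer of the bi-Whittaker category in the Whittaker module, and the error is shown to be infinitely connective. We apply this to sheaves on $\Gr$. They are approximated by their Whittaker model, which we identify with modules over the skyscraper sheaf at $1 \in \sfG$.

The second arrow is the main new ingredient. On the quantum side, the Steinberg module $\St$ plays the role of the Whittaker sheaf. The $R$-matrix makes it a module over the quantized coordinate ring, and we form
\[\cQ \coloneqq \cO(\sfB_\zeta) \otimes_{\cO(\sfG_\zeta)} \St.\]
Up to a twist, this is a deformation of the trivial $\sfB_\zeta$-module over $\Omega$. We define $\Theta$ by tensoring with it, and prove full faithfulness by a computation in rank one.

The third arrow is induction. We show that each arrow is fully faithful on the image of the previous ones, and then use Wakimoto sheaves to match the t-structures.

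\subsection*{Comparison to other work}
In \cite{ABG04} the middle category consists of dg-sheaves on the Springer resolution. It is reached from each side by a formality theorem, and the proofs use characteristic zero. Achar and Riche adapted the representation theoretic half to reductive groups in characteristic $p > h$ \cite{AR18}. We never linearize $\sfG$ near the identity and never prove that an algebra is formal. This is why bad primes cause no difficulty.

Our treatment of induction, and the use of Wakimoto sheaves, follow \cite{ABG04}. For the adjunction maps in wall crossing, compare \cite{HKS16}. The cohomology of the small quantum Borel is computed by the method of Ginzburg and Kumar \cite{GK93}. Proposition \ref{CS} is the geometric Casselman--Shalika equivalence of \cite{BGMRR19}, of which a Betti version appears in \cite{San26}. We reprove it in the Whittaker model that we need.

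The definition of $\cQ$ was suggested by the splitting of crystalline differential operators at the Steinberg weight in \cite{BMR08}, and by its quantum analogues in characteristic zero \cite{BK08, Tan12}. No localization theorem is used below.

In type $A$, character formulas for the mixed case in terms of $p$-Kazhdan--Lusztig polynomials were obtained by Elias and Losev \cite{EL17}, including for small $\ell$. We do not treat even $\ell$, $\ell \leq h$, or singular blocks. Our hypotheses on $\ell$ are those of \cite{ABG04}.

\section{Preliminaries}
Here we state the results that we import from the literature, and record some facts about Wakimoto sheaves and weights.

\subsection*{Conventions}
The functors $\Hom$, $\otimes$ and $\Ind$ are derived. We write $N$ for the number of positive roots, $|w|$ for length, and $\kk_\nu$ for the rank one module of weight $\nu$. Fix a $\Wf$-invariant Euclidean norm.

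A complex of $\kk$-modules is zero if its derived fibers at all prime ideals are zero. Our coordinate rings are flat over $\kk$. Hence $\Hom$ and $\Ind$ are computed by cobar complexes and commute with passing to fibers. We use this to reduce assertions to the case of a field.

\subsection*{The affine Hecke category}
Let $\cH$ be the universal monodromic affine Hecke category of \cite{DT25a, DT25b}, with scalars extended to $\kk$. It is rigid and generated by tilting sheaves. For $w \in W \coloneqq \Wf \ltimes \Lambda$ it contains standard and costandard sheaves $\Delta_w$ and $\nabla_w$. These multiply when lengths add, and $\nabla_w$ is inverse to $\Delta_{w^{-1}}$.

The category $\cH$ acts on the ind-completion $\cS$ of $D^b_{(I)}(\Gr)$, commuting with right convolution by Satake sheaves. The action of $\Delta_w$ is left t-exact and that of $\nabla_w$ is right t-exact. Thus tilting sheaves act t-exactly.

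Let $\delta \in \cS$ be the skyscraper at the base point. Write $t^\eta = yw$, with $w \in \Wf$ and $y$ shortest in its coset. Then $|w|$ is the number $n(\eta)$ of positive roots with $\langle \eta, \alpha^\vee \rangle < 0$, and
\[\Delta_y * \delta \simeq \Delta(\eta), \qquad \nabla_y * \delta \simeq \nabla(\eta), \qquad \Delta_w * \delta \simeq \delta[-|w|].\]

\subsection*{Whittaker categories}
Let $\cH_\chi$ and ${}_\chi\cH$ be the Iwahori--Whittaker modules, and $\cB \coloneqq {}_\chi\cH_\chi$ the bi-Whittaker category, as in Section 2 of \cite{DT25b}. Write $m \in \cH_\chi$ for the Whittaker average of the unit.

The following is proved over $\bZ$ in \cite{DT25a} and in Lemma 2.1 and Proposition 3.3 of \cite{DT25b}. It extends \cite{AB09}.

\begin{theorem}[Dhillon--Taylor]\label{DT}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item\label{DT1} There is a monoidal equivalence $\cB \simeq \IndPerf_\sfG(\sfG)$.
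\item\label{DT2} There is a monoidal functor $F: \IndPerf_\sfB(\sfB) \rightarrow \cH$ that sends $\cO(\nu)$ to $\nabla_{t^\nu}$ for dominant $\nu$, and sends $V \otimes \cO$ to the central sheaf of $V$. The functor $E \mapsto F(E) * m$ is a $\cB$-linear equivalence $\IndPerf_\sfB(\sfB) \simeq \cH_\chi$.
\item\label{DT3} The convolution pairing $\cH_\chi \otimes_\cB {}_\chi\cH \rightarrow \cH$ is fully faithful. It has a continuous $\cH$-bilinear right adjoint.
\end{enumerate}
\end{theorem}

For a $\sfB$-module $E$ we abbreviate $F(E \otimes \cO)$ to $F(E)$. By the construction of central sheaves \cite{Gai01, DT25a}, there is a natural isomorphism $F(V) * \delta \simeq S_V$.

Since $\sfG$ is simply connected, $\IndPerf_\sfG(\sfG)$ and $\IndPerf_\sfB(\sfB)$ are generated by pullbacks of representations; see Section VIII.5 of \cite{FS21} and \cite{DT25a}. Therefore direct image from these categories to $\IndPerf(\pt/\sfG)$ and $\IndPerf(\pt/\sfB)$ is conservative. It is also t-exact.

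Put $\cW \coloneqq {}_\chi\cH \otimes_\cH \cS$, a module over $\cB$. The averaging functor $\Av: \cS \rightarrow \cW$ preserves compactness, and its image generates. It has the conservative left adjoint $U = m * -$. Moreover
\begin{equation}\label{AvFacts}
U\Av \simeq \Xi * -, \qquad \Av(\Delta_w * -) \simeq \Av \simeq \Av(\nabla_w * -) \quad \text{for } w \in \Wf.
\end{equation}
Here $\Xi$ is the big tilting sheaf. It has a filtration by the $\nabla_w$ for $w \in \Wf$, each occurring once. These facts are induced from the finite Hecke category; see \cite{Tay25} and Sections 2 and 4 of \cite{DT25b}.

\subsection*{Wakimoto sheaves}
Set $J_\eta \coloneqq F(\kk_\eta)$ and $\cJ_\eta \coloneqq J_\eta * \delta$. Then $\cJ_\eta \simeq \nabla(\eta)$ for dominant $\eta$, and $\cJ_\eta \simeq \Delta(\eta)[-n(\eta)]$ for antidominant $\eta$.

\begin{lemma}\label{Wakimoto}
\leavevmode
\begin{enumerate}[label=(\alph*)]
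\item\label{Wak1} The sheaf $\cJ_\eta$ is supported on the closure of $\Gr_\eta$, and agrees with $\Delta(\eta)[-n(\eta)]$ on $\Gr_\eta$. Hence the $\cJ_\eta$ generate $D^b_{(I)}(\Gr)$.
\item\label{Wak2} It lies in perverse degrees $[0, N]$.
\item\label{Wak3} If a simple reflection $s \in \Wf$ fixes $\eta$, then $\Delta_s * J_\eta \simeq J_\eta * \Delta_s$.
\item\label{Wak4} If $\Gr_\nu$ lies in the boundary of $\Gr_\eta$, then $\|\ell\nu + \rho\| < \|\ell\eta + \rho\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $x \in W$ put $J_x \coloneqq \nabla_{xt^\nu} * \Delta_{t^{-\nu}}$ with $\nu$ very dominant, so that $J_{t^\eta} = J_\eta$. If $s$ is a simple affine reflection, then $J_{sx}$ is either $\nabla_s * J_x$ or $\Delta_s * J_x$. If $w \in \Wf$, then $|wt^\nu| = |t^\nu| - |w|$, so $J_w \simeq \Delta_w$.

Writing $t^\eta = yw$ as above gives $J_\eta \simeq A * \Delta_w$, where $A$ is a convolution of standard and costandard sheaves along a reduced expression for $y$. Such a convolution is supported on the closure of the orbit indexed by $y$, and agrees with $\Delta_y$ on that orbit. This proves \ref{Wak1}.

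Write $\eta = \nu - \nu'$ with $\nu$ and $\nu'$ dominant. Then \ref{Wak2} follows from
\[\Delta_{t^{-\nu'}} * \nabla(\nu) \simeq \cJ_\eta \simeq \nabla_{t^\nu} * \Delta(-\nu')[-n(-\nu')].\]
For \ref{Wak3}, choose $\nu$ and $\nu'$ fixed by $s$. Lengths add in $st^\nu = t^\nu s$, so $\nabla_s$ commutes with $\nabla_{t^\nu}$, and likewise with $\nabla_{t^{\nu'}}$.

For \ref{Wak4}, let $W$ act on the right of $\Lambda \otimes \mathbf{R}$ by $v \cdot wt^\eta = w^{-1}v + \ell\eta$. Then $|x|$ counts the hyperplanes $\langle v, \alpha^\vee \rangle \in \ell\bZ$ that separate $\rho$ from $\rho \cdot x$. The Bruhat order is generated by the relations $xr < x$, where $r$ is the reflection in such a hyperplane. This reflection decreases the norm of $\rho \cdot x$ unless $r \in \Wf$, and in that case it preserves both the norm and the coset $x\Wf$.
\end{proof}

\subsection*{Quantum groups}
Let $H \coloneqq \cO(\sfG_\zeta)$ and $K \coloneqq \cO(\sfB_\zeta)$ be the quantized coordinate rings \cite{Lus09}. We normalize them so that integrable modules are left comodules. The quantum Frobenius gives Hopf subalgebras $\cO(\sfG) \subset H$ and $\cO(\sfB) \subset K$; see Chapter 35 of \cite{Lus93}. They are central. This is proved over $\mathbf{C}$ in \cite{DL94}, so it holds over $\bZ[\zeta]$ by flatness, and over $\kk$ by base change.

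Over a field, $H$ and $K$ are faithfully flat over these central subalgebras \cite{Sch93}. Their fibers $H_1$ and $K_1$ at the identity are dual to the small quantum group $u$ and its Borel subalgebra $u(\fb)$ \cite{Lus90}. The toral part of $u$ is the algebra of functions on $\Lambda/\ell\Lambda$.

We need the following results of \cite{APW91, AW92, And03, RH03}. Write $\St \coloneqq V((\ell - 1)\rho)$.

\begin{theorem}\label{Quantum}
Let $\kk$ be a field, let $\mu$ be dominant, and let $w \in \Wf$.
\begin{enumerate}[label=(\alph*)]
\item\label{Q1} The complex $\Ind(\kk_\mu)$ is the dual Weyl module $H^0(\mu)$, in degree zero.
\item\label{Q2} The category $\Rep(\sfG_\zeta)$ is a direct sum of linkage classes, indexed by the orbits of $\Wf \ltimes \ell Q$ under the dot action. For any weight $\nu$, the complex $\Ind(\kk_\nu)$ is bounded and lies in the class of $\nu$.
\item\label{Q3} The module $L(\mu)$ occurs exactly once in the cohomology of $\Ind(\kk_{w \cdot \mu})$, in degree $|w|$. All other composition factors have smaller highest weight.
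\item\label{Q4} The module $\St$ has dimension $\ell^N$ and is simple over $u$.
\end{enumerate}
\end{theorem}

The next observation is standard.

\begin{lemma}\label{SumsOfRoots}
No nonempty sum $\gamma$ of distinct positive roots lies in $\ell\Lambda$.
\end{lemma}
\begin{proof}
Since $\rho - \gamma$ is a weight of the complex representation of highest weight $\rho$, we have $|\langle \rho - \gamma, \alpha^\vee \rangle| \leq h - 1$ for every simple root $\alpha$. If $\gamma \in \ell\Lambda$, then this number is $1$ modulo $\ell$. As $\ell > h$, it equals $1$, so $\gamma = 0$.
\end{proof}

In particular $w \cdot 0 \notin \ell\Lambda$ for $w \neq 1$. Thus $\eta \mapsto \eta^\sharp$ is injective, and $\ell\eta$ is linked to $\ell\eta'$ only if $\eta - \eta' \in Q$.

\section{Construction of the functor}
Here we compute $\cW$ as a module over the bi-Whittaker category, and use the answer to map $\cS$ to sheaves on $\Omega$. The root of unity plays no role in this section or the next.

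\subsection*{The Casselman--Shalika equivalence}
Define
\[\Pi: \Perf(\pt/\sfB) \rightarrow \cW, \qquad \Pi(E) \coloneqq \Av(F(E) * \delta),\]
and put $\omega \coloneqq \Pi(\kk_\rho)$. A representation $V$ of $\sfG$ acts on $\cW$ through $V \otimes \cO \in \cB$. Theorem \ref{DT}\ref{DT2} gives $F(V) * U(-) \simeq U(V * -)$. Passing to right adjoints, we get
\[\Pi(V \otimes E) \simeq V * \Pi(E).\]

\begin{proposition}\label{CS}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item\label{CS1} There is a natural isomorphism $\Pi(E \otimes \kk_\rho) \simeq \Ind_\sfB^\sfG(E) * \omega$.
\item\label{CS2} The functor $V \mapsto V * \omega$ is an equivalence $\IndPerf(\pt/\sfG) \simeq \cW$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\sfP_\alpha$ be a minimal parabolic. Let $D_\alpha$ denote induction to $\sfP_\alpha$ followed by restriction to $\sfB$. By the projective bundle formula, the cone of $D_\alpha E \rightarrow E$ has the form $E' \otimes \kk_{-\rho}$ with $E' \in \Perf(\pt/\sfP_\alpha)$. Hence Lemma \ref{KillParabolic} shows that $\Pi(- \otimes \kk_\rho)$ inverts this map.

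The composite of the $D_\alpha$ along a reduced word for the longest element $w_0$ is $\Ind_\sfB^\sfG$; see Chapter II.14 of \cite{Jan03}. Therefore $\Pi(- \otimes \kk_\rho)$ inverts $\Ind_\sfB^\sfG(E) \rightarrow E$. This proves \ref{CS1}.

If $\nu$ is strictly dominant and $w \in \Wf$, then $\nabla_w * \Delta(\nu) \simeq \Delta(w\nu)$. Consequently
\begin{equation}\label{XiFiltration}
\Xi * \Delta(\nu) \text{ is filtered by the } \Delta(w\nu) \text{ for } w \in \Wf.
\end{equation}
By Serre duality, the Weyl module of $\sfG$ with highest weight $\mu$ is $\Ind_\sfB^\sfG(\kk_{w_0 \cdot \mu})[N]$. By \ref{CS1} and \eqref{AvFacts}, it sends $\omega$ to
\[\Av(\cJ_{w_0(\mu + \rho)})[N] \simeq \Av \Delta(w_0(\mu + \rho)) \simeq \Av \Delta(\mu + \rho).\]
Now \eqref{XiFiltration} shows that
\[\Hom(\Av\Delta(\mu + \rho), \omega) \simeq \Hom(\Xi * \Delta(\mu + \rho), \nabla(\rho))\]
is $\kk$ for $\mu = 0$ and vanishes otherwise.

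Thus $\Hom_\sfG(V, \kk) \rightarrow \Hom(V * \omega, \omega)$ is an isomorphism for Weyl modules, hence for all perfect $V$. Since perfect complexes are dualizable and $\omega$ is compact, the functor in \ref{CS2} is fully faithful. By \ref{CS1}, its image contains the generators $\Av \cJ_\eta$.
\end{proof}

The proof relied on the following vanishing.

\begin{lemma}\label{KillParabolic}
The functor $\Pi$ kills every object restricted from $\Perf(\pt/\sfP_\alpha)$.
\end{lemma}
\begin{proof}
Let $\nu$ be a character of $\sfP_\alpha$, and put $s = s_\alpha$. Lemma \ref{Wakimoto}\ref{Wak3} and \eqref{AvFacts} give
\[\Pi(\kk_\nu) \simeq \Av(\Delta_s * J_\nu * \delta) \simeq \Av(J_\nu * \Delta_s * \delta) \simeq \Pi(\kk_\nu)[-1].\]
Since $U\Pi(\kk_\nu)$ is bounded, it vanishes. Hence $\Pi(V \otimes \kk_\nu) = 0$ for every representation $V$ of $\sfG$.

Let $E$ be a $\sfP_\alpha$-module that is finite projective over $\kk$. Because $\sfG/\sfP_\alpha$ is projective, $E$ is a quotient of some $V \otimes \kk_\nu$. Iterating, for every $i$ we find another such module $E_i$ with $\Pi(E) \simeq \Pi(E_i)[i]$. But $U\Pi(E)$ and $U\Pi(E_i)$ both lie in degrees $[0, N]$, by Lemma \ref{Wakimoto}\ref{Wak2} and exactness of $\Xi * -$. Hence $\Pi(E) = 0$.
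\end{proof}

\subsection*{The action of the bi-Whittaker category}
Next we upgrade Proposition \ref{CS} to a description of $\cW$ over $\cB$.

\begin{proposition}\label{Skyscraper}
There is a central point $z \in \sfG(\kk)$ such that $\cW$ is $\cB$-linearly equivalent to the category of $\cO_z$-modules in $\cB$, with $\omega$ corresponding to $\cO_z$. Under this equivalence $- * S_V$ is tensor product with $V$, naturally in $V$.
\end{proposition}
\begin{proof}
The compact object $\omega$ generates $\cW$ under the rigid category $\cB$. So $\cW$ is the category of modules over the inner endomorphism algebra $\cA \in \cB$ of $\omega$.

By Proposition \ref{CS}\ref{C\-S2}, the direct image of $\cA$ to $\pt/\sfG$ is the trivial algebra $\kk$. Direct image is t-exact and conservative, so $\cA$ is a sheaf of algebras in degree zero whose sections are $\kk$. Therefore $\cA = \cO_z$ for a point $z$ fixed by conjugation.

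The endofunctor $- * S_V$ is $\cB$-linear, so it is given by an $\cO_z$-bimodule. The underlying object is
\[\omega * S_V \simeq \Av(J_\rho * F(V) * \delta) \simeq V * \omega.\]
This lies in the heart, where a bimodule structure over the quotient $\cO_z$ of $\cO$ is unique.
\end{proof}

Translation by $z$ preserves $\sfB$ and commutes with conjugation, so we may assume that $z = 1$. The restriction of $\cO_1$ to $\sfB$ is $\cO_\Omega$. Hence
\[\cH_\chi \otimes_\cB \cW \simeq \cO_\Omega\text{-mod}(\IndPerf_\sfB(\sfB)).\]
The modules whose underlying object is perfect form the bounded coherent category $\Coh_\sfB(\Omega)$. Since $H^0(\cO_\Omega) = \kk$, its heart consists of finitely generated $\sfB$-modules. So it is generated by the characters $\kk_\eta$.

\subsection*{The functor}
Tensoring Theorem \ref{DT}\ref{DT3} with $\cS$ over $\cH$ gives an adjunction
\[\iota_!: \cH_\chi \otimes_\cB \cW \rightleftarrows \cS : \iota^!.\]
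Here $\iota_!$ is fully faithful, and $\iota^!$ is continuous and commutes with the action of Satake sheaves.

\begin{proposition}\label{ImageWakimoto}
There is an isomorphism $\iota^! \cJ_\eta \simeq \kk_{\eta - \rho}$.
\end{proposition}
\begin{proof}
Let $E \in \Perf(\pt/\sfB)$. The functor $\iota_!$ sends the free module $E \otimes \cO_\Omega$ to $F(E) * U\omega$. By Proposition \ref{CS}, naturally in $E$,
\begin{align*}
\Hom(E \otimes \cO_\Omega, \iota^!\cJ_\eta) &\simeq \Hom(\omega, \Pi(E^* \otimes \kk_\eta)) \\
&\simeq \Hom_\sfG(\kk, \Ind_\sfB^\sfG(E^* \otimes \kk_{\eta - \rho})) \simeq \Hom_\sfB(E, \kk_{\eta - \rho}).
\end{align*}
So the direct image of $\iota^!\cJ_\eta$ to $\pt/\sfB$ is $\kk_{\eta - \rho}$. It follows that $\iota^! \cJ_\eta$ lies in the heart, where it is determined by its underlying $\sfB$-module.
\end{proof}

\section{Renormalization}
Here we show that $\iota^!$ loses no information about constructible complexes. The argument is that of Propositions 4.1 and 4.4 of \cite{DT25b}, which builds on Lemma 38 of \cite{Bez16}.

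\begin{proposition}\label{Coherent}
The functor $\iota^!$ restricts to an equivalence $D^b_{(I)}(\Gr) \simeq \Coh_\sfB(\Omega)$.
\end{proposition}
\begin{proof}
Let $\cF$ and $\cG$ be constructible. Since $\iota_!$ is fully faithful, the cone of $\iota_!\iota^!\cF \rightarrow \cF$ is killed by $\iota^!$. By Lemma \ref{Kernel} it is infinitely connective, so it has no maps to the bounded complex $\cG$. Hence
\[\Hom(\cF, \cG) \simeq \Hom(\iota_!\iota^!\cF, \cG) \simeq \Hom(\iota^!\cF, \iota^!\cG).\]
By Proposition \ref{ImageWakimoto}, the functor also matches generators of the two categories.
\end{proof}

It remains to control the kernel.

\begin{lemma}\label{Kernel}
If $\iota^!\cF = 0$, then all perverse cohomology sheaves of $\cF$ vanish.
\end{lemma}
\begin{proof}
By adjunction and rigidity, $\iota^!\cF = 0$ if and only if $\Av(A * \cF) = 0$ for all compact $A \in \cH$. This is equivalent to $\Xi * A * \cF = 0$ for all tilting $A$. These functors are t-exact. So the kernel of $\iota^!$ is stable under taking perverse cohomology, and under subobjects in the heart. Every nonzero object of the heart has a nonzero constructible subobject. It therefore suffices to show that a constructible $\cF$ in the kernel is zero.

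The complex $\cF$ is built from finitely many $\cJ_\eta$. So for very dominant $\mu$, the complex $\cG \coloneqq J_\mu * \cF$ is built from sheaves $\nabla(\nu)$ with $\nu$ strictly dominant. Hence $\Hom(\Delta(\nu), \cG) = 0$ when $\nu$ is not strictly dominant. When $\nu$ is strictly dominant, \eqref{XiFiltration} then gives
\[\Hom(\Delta(\nu), \cG) \simeq \Hom(\Xi * \Delta(\nu), \cG) \simeq \Hom(\Av\Delta(\nu), \Av \cG) = 0.\]
Thus $\cG = 0$, and so $\cF = 0$.
\end{proof}

\section{The quantum Borel}
Here we construct a fully faithful functor $\Theta: \Coh_\sfB(\Omega) \rightarrow D^b\Rep(\sfB_\zeta)$ that extends Frobenius pullback.

\subsection*{The Steinberg module as a Yetter--Drinfeld module}
Recall that a half-braiding on an $H$-comodule $M$ is the same as a Yetter--Drinfeld structure. This is a left $H$-action such that the coaction sends
\[hx \mapsto h_{(1)} x_{(-1)} S(h_{(3)}) \otimes h_{(2)} x_{(0)},\]
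where $S$ is the antipode. The $R$-matrix provides two half-braidings on $\St$; see Chapter 32 of \cite{Lus93}. No fractional powers of $\zeta$ are needed, because the weights of $\St$ lie in $Q$. We choose the one for which the tensor factor acting on $\St$ lowers weights. The resulting action of $H$ has two properties.
\begin{enumerate}[label=(\roman*)]
\item\label{YD1} The subalgebra $\cO(\sfG)$ acts through its counit. Indeed, the quasi-$R$-matrix at $\zeta$ lies in $u \otimes u$, and the toral factor is trivial on $\ell\Lambda \times Q$.
\item\label{YD2} For each simple root $\alpha$, some element of $\ker(H \rightarrow K)$ acts as $F_\alpha$ times an invertible diagonal operator. Take the matrix coefficient of the fundamental Weyl module from weight $\varpi_\alpha - \alpha$ to weight $\varpi_\alpha$. The only term of the quasi-$R$-matrix that contributes is a unit multiple of $E_\alpha \otimes F_\alpha$.
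\end{enumerate}

\subsection*{The kernel of the functor}
Suppose that $P$ is a right $H$-module and a $K$-bicomodule, and that the action map is a map of bicomodules. By the Yetter--Drinfeld identity, the formula
\begin{equation}\label{Coaction}
p \otimes x \mapsto p_{(-1)} x_{(-1)} S(p_{(1)}) \otimes (p_{(0)} \otimes x_{(0)})
\end{equation}
defines a $K$-coaction on the underived tensor product of $P$ and $\St$ over $H$. Applying this to the bar resolution of $K$, we get a simplicial $\sfB_\zeta$-module
\[\cQ = K \otimes_H \St, \qquad \cQ_n = K \otimes H^{\otimes n} \otimes \St.\]

Similarly $\cO_\Omega = \cO(\sfB) \otimes_{\cO(\sfG)} \kk$ is represented by the simplicial commutative algebra with terms $\cO(\sfB) \otimes \cO(\sfG)^{\otimes n}$. The group $\sfB$ acts on it by conjugation. Let this algebra act on $\cQ_n$ factor by factor. Centrality and \ref{YD1} show that the action commutes with the face maps. Centrality also shows that it is compatible with \eqref{Coaction}. Thus $\cQ$ is an $\cO_\Omega^{[1]}$-module in complexes of $\sfB_\zeta$-modules.

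\begin{proposition}\label{LineBundle}
There is an equivariant isomorphism $\cQ \otimes_{\cO_\Omega} \kk \simeq \kk_{(\ell - 1)\rho}$.
\end{proposition}
\begin{proof}
Projection of $\St$ onto its highest weight space gives an equivariant $\cO_\Omega$-linear map $\cQ \rightarrow \kk_{(\ell - 1)\rho}$. We claim that it induces the required isomorphism. To check this we may assume that $\kk$ is a field.

By flatness of $H$ and $K$ over their Frobenius centers, the left side is computed by the bar complex for
\[K_1 \otimes_{H_1} \St.\]
By the normal basis theorem \cite{Sch92}, $H_1$ is free over the subalgebra $A$ of $K_1$-coinvariants, and $K_1 \simeq \kk \otimes_A H_1$. So we must compute $\kk \otimes_A \St$.

The algebra $A$ is dual to the quotient of $u$ by the one-sided ideal generated by the augmentation ideal of $u(\fb)$. Hence it has dimension $\ell^N$. Its weights are sums of negative roots, and its zero weight space is $\kk$, so it is local.

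By Theorem \ref{Quantum}\ref{Q4}, the $F_\alpha$ generate $\St$ from its highest weight vector. So \ref{YD2} implies that $H^0(K_1 \otimes_{H_1} \St)$ is the highest weight line. By Nakayama's lemma $\St$ is a cyclic $A$-module. It has dimension $\ell^N$, so it is free of rank one.
\end{proof}

Now define
\[\Theta(\cF) \coloneqq \kk_{-(\ell - 1)\rho} \otimes \cQ \otimes_{\cO_\Omega} \cF^{[1]}.\]
This functor is linear over $\Perf(\pt/\sfB)$. Proposition \ref{LineBundle} gives $\Theta(E) \simeq E^{[1]}$ for every $\sfB$-module $E$. In particular $\Theta$ sends $\Coh_\sfB(\Omega)$ into $D^b\Rep(\sfB_\zeta)$.

\subsection*{Full faithfulness}
The functor $\Theta$ compares two $\Ext$ algebras of the same size. The point is to see that it does not kill any generator.

\begin{proposition}\label{Borel}
The functor $\Theta$ is fully faithful.
\end{proposition}
\begin{proof}
We may assume that $\kk$ is a field. The source is generated by $\kk$ under the action of $\Perf(\pt/\sfB)$. So it suffices to show that $\Theta$ induces an isomorphism between the inner endomorphisms of $\kk$ on the two sides. These are bounded below complexes of $\sfB$-modules. On cohomology we get a $\sfB$-equivariant algebra homomorphism
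\[\kappa: \Ext^*_{\cO_\Omega}(\kk, \kk) \rightarrow \Ext^*_{u(\fb)}(\kk, \kk).\]
Forgetting equivariance, the Koszul complex identifies $\cO_\Omega$ with the exterior algebra on $(\fg/\fb)^*[1]$. Thus the source of $\kappa$ is $\Sym(\fg/\fb[-2])$. By Lemma \ref{GK}, it suffices to show that $\kappa$ is injective on $\fg/\fb$.

If not, then its kernel contains a $\sfB$-stable line, whose weight $\gamma$ is a positive root. For each simple root $\beta \neq \gamma$, this line has nonzero image in the $\sfP_\beta$-module $\fg/\mathfrak{p}_\beta$. The image is a lowest weight line, so $\langle \gamma, \beta^\vee \rangle \leq 0$. No positive root is antidominant, so $\gamma$ must be simple. This contradicts Lemma \ref{RankOne}.
\end{proof}

The first lemma is due to Ginzburg and Kumar in characteristic zero. We recall their argument to show that the characteristic is irrelevant.

\begin{lemma}\label{GK}
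Over a field, $\Ext^*_{u(\fb)}(\kk, \kk)$ is generated in degree two and has the same Hilbert series as $\Sym(\fg/\fb[-2])$.
\end{lemma}
\begin{proof}
Let $u(\mathfrak{n}) \subset u(\fb)$ be generated by the $F_\alpha$. The toral part of $u(\fb)$ is semisimple. So we want the part of $\Ext^*_{u(\mathfrak{n})}(\kk, \kk)$ with weights in $\ell\Lambda$.

The PBW basis and the straightening relations are defined over $\bZ[\zeta, 1/\ell]$. As in \cite{GK93}, they give a filtration of $u(\mathfrak{n})$ whose associated graded algebra is generated by $\zeta$-commuting root vectors with vanishing $\ell$-th powers. Over any field, the cohomology of this algebra has a basis of monomials in classes $y_\gamma$ and $x_\gamma$, indexed by the positive roots \cite{BO08}. Here $y_\gamma$ has degree one and weight $\gamma$, and occurs at most once. The class $x_\gamma$ has degree two and weight $\ell\gamma$.

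By Lemma \ref{SumsOfRoots}, the monomials with weight in $\ell\Lambda$ are those involving only the $x_\gamma$. They have even degree. So this part of the multiplicative spectral sequence degenerates, and the claim follows.
\end{proof}

The second lemma is where we use the formula for $\cQ$.

\begin{lemma}\label{RankOne}
If $\alpha$ is a simple root, then $\kappa$ is nonzero on the $\alpha$-weight line of $\fg/\fb$.
\end{lemma}
\begin{proof}
Let $\sfL$ be the Levi subgroup with roots $\pm\alpha$. Let $\St_\sfL$ be the quotient of $\St$ with weights in $(\ell - 1)\rho + \bZ\alpha$. It has dimension $\ell$, and is free over $C \coloneqq \kk[F_\alpha]/F_\alpha^\ell$. The algebra $H$ acts on it through $H_\sfL \coloneqq \cO(\sfL_\zeta)$, by the $R$-matrix of $\sfL$.

Repeating the construction for $\sfL$ gives a complex $\cQ_\sfL \coloneqq K_\sfL \otimes_{H_\sfL} \St_\sfL$ over $\Omega_\sfL \coloneqq \{1\} \times_\sfL (\sfB \cap \sfL)$. Proposition \ref{LineBundle} holds for it with the same proof. Functoriality of the bar construction gives a map
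\[\cQ \otimes_{\cO_\Omega} \cO_{\Omega_\sfL} \rightarrow \cQ_\sfL,\]
equivariant for the quantum Borel of $\sfL$. It becomes an isomorphism after tensoring with $\kk$ over $\cO_{\Omega_\sfL}$. So it is an isomorphism by Nakayama's lemma.

As an $\cO_\Omega$-module, $\cO_{\Omega_\sfL}$ is an extension of $\kk$ by $\kk[1]$ whose class in $\Ext^2_{\cO_\Omega}(\kk, \kk)$ has weight $\alpha$. If $\kappa$ killed this weight line, then $\cQ_\sfL$ would be isomorphic to $\kk \oplus \kk[1]$ as a complex of $C$-modules. In particular it would not be perfect over $C$.

However $\sfL$ is the product of a torus with $\mathrm{SL}_2$ or $\mathrm{GL}_2$. So $K_\sfL = H_\sfL/bH_\sfL$, where $b$ is an off-diagonal matrix entry. This element is not a zero divisor, and it spans a $K_\sfL$-sub-bicomodule. Hence multiplication by $b$ gives a two term equivariant resolution of $K_\sfL$ by free right $H_\sfL$-modules. Applying \eqref{Coaction} to this resolution represents $\cQ_\sfL$ by a complex
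\[\kk_\nu \otimes \St_\sfL \otimes\, \kk_{\nu'} \rightarrow \St_\sfL\]
for some weights $\nu$ and $\nu'$. Both terms are free over $C$, a contradiction.
\end{proof}

\section{The induction theorem}
Here we prove that induction is fully faithful on the image of $\Theta$. In characteristic zero this is the induction theorem of \cite{ABG04}, and we adapt its proof by wall crossing.

\begin{proposition}\label{Induction}
The complexes $\Ind(\kk_{\ell\eta})$ are bounded and finitely generated. The functor $\Ind$ is fully faithful on the thick subcategory generated by the $\kk_{\ell\eta}$ for $\eta \in \Lambda$.
\end{proposition}
\begin{proof}
For dominant $\mu$, the natural map from the dual Weyl module to $\Ind(\kk_\mu)$ is an isomorphism on fibers, hence an isomorphism. The first assertion now follows from Lemma \ref{Koszul} and the tensor identity. For the second we may assume that $\kk$ is a field.

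If $\eta - \eta' \notin Q$, then $\Hom(\kk_{\ell\eta}, \kk_{\ell\eta'})$ vanishes by Proposition \ref{Borel}, because the center of $\sfG$ acts trivially on $\Omega$. The corresponding $\Hom$ between induced complexes vanishes by linkage. So we need only consider weights that differ by an element of $Q$.

Let $\cD$ be the thick subcategory generated by the $\kk_{\ell\eta}$ for $\eta \in Q$. For a weight $\lambda$ and $E \in \cD$, put
\[\Phi_\lambda(E) \coloneqq \Ind(\kk_\lambda \otimes E).\]
This lies in the linkage class of $\lambda$. For regular $\lambda$, consider the following assertion.
\begin{enumerate}
\item[$(\star_\lambda)$] There is an isomorphism $\Hom(\kk, E) \simeq \Hom(\Phi_\lambda \kk, \Phi_\lambda E)$, natural in $E \in \cD$.
\end{enumerate}
If it holds, then the endomorphisms of $\Phi_\lambda\kk$ are scalars. By Yoneda's lemma, the isomorphism is then a scalar multiple of the map induced by $\Phi_\lambda$. So it suffices to prove $(\star_{\ell\eta})$ for all $\eta \in \Lambda$.

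Frobenius reciprocity and $\Ind(\kk) = \kk$ give $(\star_0)$. We will propagate this to every regular weight.

Let $\lambda$ be regular and let $\mu$ lie in the closure of its alcove. Let $M$ be the Weyl module with extremal weight $\mu - \lambda$. Tensoring with $M$ and with $M^*$, and projecting to linkage classes, gives biadjoint translation functors $T$ and $T'$ between the classes of $\lambda$ and $\mu$. By the tensor identity, $M \otimes \Phi_\lambda$ has a functorial filtration with pieces $\Phi_{\lambda + \gamma}$, for $\gamma$ running through the weights of $M$. The pieces that survive projection are determined by Lemma II.7.7 of \cite{Jan03}, which concerns only alcove geometry.

If $\mu$ is regular, this gives $T\Phi_\lambda \simeq \Phi_\mu$ and $T'\Phi_\mu \simeq \Phi_\lambda$. So $(\star_\lambda)$ and $(\star_\mu)$ are equivalent by adjunction.

Next let $\lambda < \lambda'$ lie in adjacent alcoves and be exchanged by reflection in the common wall. Since $\ell > h$, there is a weight $\mu$ on this wall and on no other; see II.6.3 of \cite{Jan03}. Now we get $T\Phi_\lambda \simeq \Phi_\mu \simeq T\Phi_{\lambda'}$ and a triangle of functors
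\begin{equation}\label{WallTriangle}
\Phi_\lambda \xrightarrow{a} T'\Phi_\mu \xrightarrow{b} \Phi_{\lambda'}.
\end{equation}

We claim that the adjoint maps $T\Phi_\lambda \rightarrow \Phi_\mu$ and $\Phi_\mu \rightarrow T\Phi_{\lambda'}$ are isomorphisms. Evaluate them on $\kk_{\ell\eta}$ with $\eta$ very dominant. Then \eqref{WallTriangle} is a short exact sequence of nonzero modules, so $a$ and $b$ are nonzero. Their adjoints are nonzero endomorphisms of $H^0(\mu + \ell\eta)$, hence invertible. All of these constructions commute with tensoring by $V^{[1]}$, for $V$ with weights in $Q$. So Lemma \ref{Koszul} extends the claim to all of $\cD$.

Thus $a$ is a unit and $b$ is a counit, and
\[\Phi_{\lambda'} \simeq \cone(\mathrm{id} \rightarrow T'T) \circ \Phi_\lambda, \qquad \Phi_\lambda \simeq \fib(T'T \rightarrow \mathrm{id}) \circ \Phi_{\lambda'}.\]
It follows that both $\Hom(\Phi_{\lambda'}\kk, \Phi_{\lambda'}E)$ and $\Hom(\Phi_\lambda\kk, \Phi_\lambda E)$ are naturally isomorphic to the cone of
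\[T: \Hom(\Phi_{\lambda'}\kk, \Phi_\lambda E) \rightarrow \Hom(T\Phi_{\lambda'}\kk, T\Phi_\lambda E).\]
Hence $(\star_\lambda)$ and $(\star_{\lambda'})$ are equivalent. Any two alcoves are joined by a gallery, so the proof is complete.
\end{proof}

Twice above we reduced to very dominant weights, as follows.

\begin{lemma}\label{Koszul}
Fix $\eta \in \Lambda$ and an integer $j$. Then $\kk_\eta$ lies in the thick subcategory of $\Perf(\pt/\sfB)$ generated by the modules $V \otimes \kk_{\eta + 2i\rho}$, where $i \geq j$ and $V$ is a representation of $\sfG$ with weights in $Q$.
\end{lemma}
\begin{proof}
Let $V$ be the dual Weyl module of highest weight $2\rho$. The surjection $V \rightarrow \kk_{2\rho}$ gives a finite exact Koszul complex
\[0 \rightarrow \kk \rightarrow V^* \otimes \kk_{2\rho} \rightarrow \wedge^2 V^* \otimes \kk_{4\rho} \rightarrow \cdots.\]
Twist it by $\kk_{\eta + 2i\rho}$ and use descending induction on $i$.
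\end{proof}

\section{Proof of the equivalence}
We now have three fully faithful functors. It remains to identify the image of their composite and to match the t-structures. Set
\[\Psi \coloneqq \Ind \circ \Theta \circ (\kk_\rho \otimes \iota^!): D^b_{(I)}(\Gr) \rightarrow D^b\Rep(\sfG_\zeta).\]
Propositions \ref{Coherent}, \ref{Borel} and \ref{Induction} show that $\Psi$ is fully faithful. Proposition \ref{ImageWakimoto} gives
\begin{equation}\label{WakimotoInduced}
\Psi(\cJ_\eta) \simeq \Ind(\kk_{\ell\eta}).
\end{equation}
Proposition \ref{Skyscraper}, linearity of $\Theta$ and the tensor identity give a natural isomorphism $\Psi(\cF * S_V) \simeq \Psi(\cF) \otimes V^{[1]}$.

\subsection*{Standard objects}
First we work over a field.

\begin{proposition}\label{Standards}
If $\kk$ is a field, then $\Psi\Delta(\eta) \simeq V(\eta^\sharp)$ and $\Psi\nabla(\eta) \simeq H^0(\eta^\sharp)$.
\end{proposition}
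\begin{proof}
Put $r(\eta) \coloneqq \|\ell\eta + \rho\| = \|\eta^\sharp + \rho\|$. Only finitely many $\eta$ have $r(\eta)$ below a given bound. Let $\cS_{\leq r}$ be the triangulated category generated by the $\Delta(\eta)$ with $r(\eta) \leq r$. Let $\cR_{\leq r}$ be generated by the corresponding $L(\eta^\sharp)$. Define $\cS_{< r}$ and $\cR_{< r}$ similarly.

Let $r = r(\eta)$. Parts \ref{Wak1} and \ref{Wak4} of Lemma \ref{Wakimoto} show that
\[\cJ_\eta[n(\eta)], \qquad \Delta(\eta), \qquad \nabla(\eta)\]
lie in $\cS_{\leq r}$ and are isomorphic modulo $\cS_{< r}$.

The Weyl group element carrying $\ell\eta + \rho$ to the dominant chamber has length $n(\eta)$, since $\ell > h$. Moreover $\|\mu + \rho\|$ is strictly increasing in the dominance order on dominant weights. So Theorem \ref{Quantum} shows that
\[\Ind(\kk_{\ell\eta})[n(\eta)], \qquad V(\eta^\sharp), \qquad H^0(\eta^\sharp)\]
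lie in $\cR_{\leq r}$ and are isomorphic to $L(\eta^\sharp)$ modulo $\cR_{< r}$.

By \eqref{WakimotoInduced} and induction on $r$, the functor $\Psi$ restricts to equivalences $\cS_{\leq r} \simeq \cR_{\leq r}$. It also identifies $\Delta(\eta)$ with $V(\eta^\sharp)$ modulo $\cR_{< r}$.

Now $\Delta(\eta)$ is left orthogonal to $\cS_{< r}$, which is generated by costandard sheaves. Likewise $V(\eta^\sharp)$ is left orthogonal to $\cR_{< r}$, which is generated by induced modules. An object of the left orthogonal is determined by its image in the quotient category. Hence $\Psi\Delta(\eta) \simeq V(\eta^\sharp)$. The same argument with right orthogonals treats $\nabla(\eta)$.
\end{proof}

\subsection*{Proof of Theorem \ref{Main}}
Return to general $\kk$. By Proposition \ref{Standards}, all derived fibers of $\Psi\Delta(\eta)$ and $\Psi\nabla(\eta)$ lie in degree zero. So these complexes are modules that are projective over $\kk$.

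The connective part of $D^b_{(I)}(\Gr)$ is generated under extensions by the objects $\Delta(\eta) \otimes M[i]$, with $i \geq 0$ and $M$ a finitely generated $\kk$-module. The coconnective part is generated by the $\nabla(\eta) \otimes M[-i]$. Therefore $\Psi$ is t-exact, and it restricts to a fully faithful functor
\[\Perv_{(I)}(\Gr) \rightarrow \Rep_0(\sfG_\zeta).\]

We show that this is essentially surjective. The $\eta^\sharp$-weight space of $\Psi\Delta(\eta)$ is an invertible $\kk$-module. The map to $\Psi\Delta(\eta)$ from its tensor product with $V(\eta^\sharp)$ is an isomorphism on fibers, hence an isomorphism. So the image of $\Psi$ contains $V(\eta^\sharp) \otimes M$ for every finitely generated $M$.

Let $X \in \Rep_0(\sfG_\zeta)$ be nonzero, and let $\mu$ be a maximal weight of $X$. Then $\mu$ is the highest weight of a composition factor of some fiber, so $\mu = \eta^\sharp$ for some $\eta$. The natural map $V(\mu) \otimes X_\mu \rightarrow X$ is an isomorphism in weight $\mu$. Its kernel and cokernel lie in $\Rep_0(\sfG_\zeta)$, because $\kk$ has global dimension at most one. Each of them has a strictly smaller set of dominant weights lying below one of its weights. By induction they are in the image of $\Psi$, and hence so is $X$.

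This proves the equivalence, together with (a) and (b). Over a field, $\IC(\eta)$ and $L(\eta^\sharp)$ are the simple quotients of $\Delta(\eta)$ and $V(\eta^\sharp)$. So Proposition \ref{Standards} gives (c). \qed

\subsection*{Proof of Corollary \ref{Characters}}
In the Grothendieck group, the coefficient of $[\Delta(\nu)]$ in a constructible complex is $(-1)^{\dim \Gr_\nu}$ times the Euler characteristic of its stalk at $t^\nu$. Apply $\Psi$ to this expansion of $[\IC(\eta)]$. \qed

\end{document}
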